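\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ep}{\epsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\En}{\operatorname{Energy}}
\newcommand{\dist}{\operatorname{dist}}

\title{Random walk on uniform quadrangulations:\\ cover time, hitting time, and mixing time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider simple random walk on a uniform quadrangulation of the sphere with $n$ faces. We prove that its cover time is of order $n(\log n)^2$, its maximal hitting time is of order $n\log n$, and its relaxation, mixing and uniform mixing times are of order $n$. All of these estimates are sharp up to constant factors.

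The upper bounds follow from one inequality. Simultaneously for all pairs of connected sets with stationary mass at least $\ep$, the effective resistance between the two sets is at most a constant times $\log\ep^{-1}$, plus a random error with an exponential tail. To prove it, we compare Dirichlet energies on the map and on its square-tiled Riemann surface, and we explore the map along a Brownian motion on that surface. The lower bound for the mixing time comes from comparing low-congestion path systems on maps of two different sizes.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Much is known about random walk near a typical vertex of a large random planar map. The uniform infinite planar triangulation (UIPT) and quadrangulation (UIPQ) are recurrent~\cite{GN}. For the UIPT and several other infinite maps, Gwynne and Miller~\cite{GM} bounded the effective resistance to distance $r$ by a power of $\log r$, and used this to compute the spectral dimension. The displacement exponent was identified in~\cite{GM,GH}. More recently, scaling limits for the walk have been obtained on tree-weighted maps~\cite{Hol,OAItree} and on FK--Ising maps~\cite{OAIising}.

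The cover time, maximal hitting time and mixing time of a \emph{finite} map depend on its worst vertices, so these results do not determine them. The aim of this paper is to find their orders for the uniform quadrangulation with $n$ faces. We obtain the following.
\begin{itemize}
\item The cover time is of order $n(\log n)^2$ and the maximal hitting time is of order $n\log n$ (Theorem~\ref{thm-cover}).
\item The relaxation time, the mixing time and the uniform mixing time are of order $n$ (Theorem~\ref{thm-mix}).
\item The effective resistance between two connected sets is at most logarithmic in the inverse of their masses, at all locations and scales at once (Theorem~\ref{thm-res}).
\end{itemize}

To our knowledge, the earlier upper bounds for this model were all off by a power of $n$. Leh\'ericy~\cite{Leh} bounded the uniform mixing time by $n^{3/2+o(1)}$ using isoperimetry. Bounding resistance by the diameter, which is of order $n^{1/4}$~\cite{CS}, gives $n^{5/4+o(1)}$ for each of the times above. In the other direction, Jonasson and Schramm~\cite{JS} proved that planar graphs of bounded degree have cover time at least of order $n(\log n)^2$. The two-dimensional torus has cover time of this order~\cite{DPRZ}. So a uniform quadrangulation, despite its fractal geometry, is covered as quickly as a grid.

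As in~\cite{GM}, we compare Dirichlet energies on the map and on an object which carries a conformal structure. In~\cite{GM} the comparison object is the mated-CRT map, reached through the strong coupling of~\cite{GHS}. That coupling loses powers of $\log n$, which we cannot afford, and it does not cover quadrangulations. We use the Riemann surface glued from the faces of the map instead, since the energy comparison that we need then holds with constant one. Paths of low congestion appear both in~\cite{GM} and in our lower bound on the mixing time, where we compare maps with $n$ and $n+6$ faces.

The main difficulty is that a union bound over all vertices requires \emph{exponential} tails for resistances, uniformly over scales. The convergence of the uniformized surface to Liouville quantum gravity, stated in~\cite{OAIconf} for a family of models which includes ours, has no rate and does not supply such tails. We obtain them from the spatial Markov property, and no result on Liouville quantum gravity is used.

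Several ingredients come from earlier work. Peeling along a random walk is due to Benjamini and Curien~\cite{BC}. The Riemann surface of a random map was studied by Gill and Rohde~\cite{GR} and, in combination with peeling, by Curien~\cite{Cur15}. The form of peeling that we use is Budd's~\cite{Budd}. Lemma~\ref{lem-cross} is a version of the classical reciprocity for extremal length, and planar duality is also used to bound resistances or extremal lengths in~\cite{BDG,OAIconf}. The passage from all-pairs routings to eigenvalues in Sections~\ref{sec-congestion} and~\ref{sec-proofs} follows Biswal, Lee and Rao~\cite{BLR}.

\subsection{Quadrangulations and their surfaces}

A \emph{quadrangulation} is a planar map, with multiple edges allowed, in which each face has degree four. It is \emph{rooted} if it has a distinguished oriented edge, and the \emph{root face} is the face to the left of this edge. Let $Q_n$ be uniform among rooted quadrangulations of the sphere with $n$ faces. It is bipartite and has $n+2$ vertices, $2n$ edges and $4n$ corners. Its law is invariant under re-rooting at a uniform oriented edge. The stationary measure of simple random walk is $\pi(v)=\deg(v)/(4n)$.

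Given a quadrangulation $Q$, take a unit square for each face and glue the squares along the edges of $Q$. This produces a Riemann surface $S=S(Q)$, which is flat away from the vertices. \emph{Brownian motion on $S$} is Euclidean Brownian motion in the flat charts. It a.s.\ avoids the vertices, and in every conformal chart it is a time change of planar Brownian motion.

\subsection{Main results}

Let $H(x,y)$ be the expected hitting time of $y$ for simple random walk on $Q_n$ started from $x$, and let $t_{\rm hit}=\max_{x,y}H(x,y)$. Let $t_{\rm cov}$ be the expected time to visit every vertex, maximized over the starting point. These expectations are conditional on $Q_n$.

\begin{thm}\label{thm-cover}
There is a constant $C>1$ such that, with probability tending to $1$ as $n\to\infty$,
\[
C^{-1}n(\log n)^2\le t_{\rm cov}\le Cn(\log n)^2
\qquad\text{and}\qquad
C^{-1}n\log n\le t_{\rm hit}\le Cn\log n .
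\]
\end{thm}

In particular $t_{\rm hit}/t_{\rm cov}\to0$, so by a theorem of Aldous~\cite{Ald} the actual time taken to cover $Q_n$ is concentrated around $t_{\rm cov}$.

Since $Q_n$ is bipartite, mixing times refer to the lazy walk, which holds with probability $1/2$. Let $p_t$ be its transition kernel and let $t_{\rm rel}$ be the inverse of its spectral gap. Let $t_{\rm mix}$ be its total variation mixing time with threshold $1/4$, and set
\[
t_{\rm unif}=\min\Big\{t:\max_{x,y}\big|p_t(x,y)/\pi(y)-1\big|\le \tfrac12\Big\}.
\]
One always has $(t_{\rm rel}-1)\log 2\le t_{\rm mix}\le t_{\rm unif}$~\cite{LP}.

\begin{thm}\label{thm-mix}
There is a constant $C>1$ such that for all $n\ge2$ and $s\ge1$,
\[
\PP[t_{\rm unif}\ge sn]\le Ce^{-s/C}
\qquad\text{and}\qquad
\PP[t_{\rm rel}\le n/s]\le C/s .
\]
\end{thm}

The upper bounds in both theorems are consequences of the next result. Effective resistance, denoted by $\cR$, is recalled in Section~\ref{sec-energy}. A set of vertices is \emph{connected} if it is non-empty and induces a connected subgraph.

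\begin{thm}\label{thm-res}
There are a constant $C>1$ and random variables $\Xi_n\ge0$, with $\PP[\Xi_n>s]\le Ce^{-s/C}$ for all $n\ge 2$ and $s>0$, such that for every pair of disjoint connected sets $A,B$ of vertices of $Q_n$,
\begin{equation}\label{eqn-res}
\cR(A\lra B)\le C\log\frac1{\min\{\pi(A),\pi(B)\}}+\Xi_n .
\end{equation}
\end{thm}

\begin{remark}
We do not prove that the rescaled times converge. We expect the argument to adapt to other maps with bounded face degrees and a spatial Markov property, such as uniform triangulations, but we only treat quadrangulations.
\end{remark}

\subsection{Outline}

Section~\ref{sec-prelim} contains the deterministic comparisons between $Q$ and $S(Q)$ and reviews peeling. Section~\ref{sec-res} proves the tail estimate behind Theorem~\ref{thm-res}. Section~\ref{sec-congestion}, which is independent of Section~\ref{sec-res}, shows that a routing between all pairs of vertices cannot have small congestion. The main theorems are deduced in Section~\ref{sec-proofs}.

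\section{Preliminaries}\label{sec-prelim}

\subsection{Basic notation}

We write $a\preceq b$ if $a\le Cb$ for a universal constant $C$, and $a\asymp b$ if also $b\preceq a$. The letters $c$ and $C$ denote positive universal constants whose values may change. If $K$ is a map or a set of faces, $\cV(K)$ is the set of its vertices. An infinite quadrangulation is always locally finite and one-ended, so that its surface is homeomorphic to the plane.

\subsection{Dirichlet energy and effective resistance}\label{sec-energy}

For a function $g$ on the vertices of a graph, let $\En(g)=\sum_{\{x,y\}}(g(x)-g(y))^2$, where edges are counted with multiplicity. For disjoint sets $A,B$ of vertices,
\[
\cR(A\lra B)^{-1}=\inf\{\En(g): g|_A=0,\ g|_B=1\}.
\]
We set $\cR(A\lra B)=0$ if $A\cap B\ne\emptyset$. Resistance does not increase when $A$ or $B$ is enlarged.

In a finite connected graph, the \emph{potential} from $A$ to $B$ is the function $a$ which equals $0$ on $A$, equals $R:=\cR(A\lra B)$ on $B$, and is harmonic elsewhere. Its gradient is the unit current.

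\begin{lem}\label{lem-potential}
Let $A,B$ be disjoint and connected, and let $a$ be the potential from $A$ to $B$.
\begin{enumerate}
\item $a$ changes by at most $1$ along each edge.
\item Every non-empty set of the form $\{a\le r\}$, $\{a\ge r\}$ or $\{a>r\}$ is connected.
\item If $0\le r<r'\le R$, then $(a\vee r)\wedge r'$ has energy at most $r'-r$. In particular, $\cR(\{a\le r\}\lra\{a\ge r'\})\ge r'-r$.
\end{enumerate}
\end{lem}
\begin{proof}
The second assertion is the maximum principle. For $u\in[0,R)$, the increments of $a$ along the edges from $\{a\le u\}$ to $\{a>u\}$ add up to $1$. This gives the first assertion. Integrating over $u\in[r,r']$ gives $\sum_e|\nabla_ea|\,|\nabla_eg|=r'-r$ for $g=(a\vee r)\wedge r'$. Since $|\nabla_eg|\le|\nabla_ea|$, the third assertion follows.
\end{proof}

\subsection{Comparison with the square-tiled surface}

If $g$ is a function on the vertices of a quadrangulation, let $\hat g$ be its extension to $S$ by bilinear interpolation in each square. On a square, each partial derivative of $\hat g$ is a convex combination of the increments of $g$ along two opposite sides. The integral of $|\nabla\hat g|^2$ over the square is thus at most half the sum of the four squared increments. Each edge accounts for two sides of squares, so
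\begin{equation}\label{eqn-energy}
\int_S|\nabla\hat g|^2\le\En(g).
\end{equation}
No bound on vertex degrees is needed here. We will use two consequences of~\eqref{eqn-energy}.

\begin{lem}\label{lem-cross}
Let $A_1,B_1,A_2,B_2$ be connected sets of vertices in a finite or infinite quadrangulation. Suppose that each of $A_1,B_1$ meets each of $A_2,B_2$. Then
\[
\cR(A_1\lra B_1)\,\cR(A_2\lra B_2)\le1 .
\]
\end{lem}
\begin{proof}
We may assume that $A_i\cap B_i=\emptyset$. Let $g_i$ take values in $[0,1]$, with $g_i=0$ on $A_i$ and $g_i=1$ on $B_i$. By hypothesis there is a closed path made of four consecutive pieces, lying in $A_1$, $B_2$, $B_1$ and $A_2$. The map $\Psi=(\hat g_1,\hat g_2)$ sends these pieces into the four sides of $[0,1]^2$, in cyclic order. The image of the path therefore winds once around each point of $(0,1)^2$. As $S$ is simply connected, $\Psi(S)\supset(0,1)^2$. By the area formula, the Cauchy--Schwarz inequality and~\eqref{eqn-energy},
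\[
1\le\int_S|\det D\Psi|\le\En(g_1)^{1/2}\En(g_2)^{1/2}. \qedhere
\]
\end{proof}

Now let $Q$ be finite and let $a$ and $R$ be as in Lemma~\ref{lem-potential}. The values of $a$ at the corners of a face differ by at most $2$. For $r\in[0,R-3]$, let $E_r\subset S$ be the union of the vertices, edges and closed faces on which $\hat a\le r$. Let $F_r$ be the union of those on which $\hat a\ge r+1$. These sets are compact, connected and disjoint, and each point at which $\hat a\ge r+3$ belongs to $F_r$.

\begin{lem}\label{lem-loop}
There is a universal $q_*>0$ with the following property. With probability at least $q_*$, Brownian motion on $S$ started from any non-vertex point of $E_r$ traces a loop separating $E_r$ from $F_r$ before it hits $F_r$.
\end{lem}
\begin{proof}
One component of $S\setminus(E_r\cup F_r)$ is a ring domain separating the two sets. Its modulus is at least $1/\int|\nabla f|^2$ for every Lipschitz $f$ with $f=0$ on $E_r$ and $f=1$ on $F_r$~\cite[Chapter~4]{Ahl}. Take $f=\hat g$ with $g=((a-r)\vee0)\wedge1$. By Lemma~\ref{lem-potential} and~\eqref{eqn-energy}, the modulus is at least $1$.

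Hence the ring contains a conformal image of $\{1<|z|<e^{2\pi}\}$ which separates $E_r$ from $F_r$. The Brownian motion must hit the image of the middle circle before it hits $F_r$. From there, by conformal invariance, it has a fixed positive probability of closing a non-contractible loop before leaving this annulus.
\end{proof}

\subsection{Peeling}\label{sec-peeling}

A \emph{quadrangulation with half-perimeter $p$} is a planar map with an external face of degree $2p$, not necessarily simple, whose other faces have degree four. It is rooted on the external face. The case $p=0$ is the one-vertex map. For $p\ge1$, the number of such maps with $N$ inner faces and the critical partition function are (see~\cite{BG,Cur23})
\[
W_N^{(p)}=\frac{3^N(2p)!\,(2N+p-1)!}{p!\,(p-1)!\,N!\,(N+p+1)!},
\qquad
Z_p=\sum_N12^{-N}W_N^{(p)}=\frac{2^{p+1}(2p)!}{p!\,(p+2)!},
\]
and $Z_0=1$. Set
\[
h(p)=2p\,4^{-p}\binom{2p}{p},\qquad \Gamma_p=\frac{8^ph(p)}{4\sqrt\pi}.
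\]
Since $h(p+1)/h(p)=1+1/(2p)$, the ratio $h(p)/\sqrt p$ increases from $1$ to $2/\sqrt\pi$. The quotient $(2N+p-1)!/(N!(N+p+1)!)$ equals $\binom{2N+p+1}{N}/((2N+p)(2N+p+1))$. Stirling's formula then gives, for $N,p\ge1$,
\begin{equation}\label{eqn-W}
W_N^{(p)}\le\Gamma_p12^NN^{-5/2},
\qquad
W_N^{(p)}=\Gamma_p12^NN^{-5/2}e^{O(p^2/N)}\quad\text{if }N\ge p^2 .
\end{equation}
Let $N_k$ have the law $\PP[N_k=N]=12^{-N}W_N^{(k)}/Z_k$. As $\Gamma_k/Z_k\asymp k^3$, we get from~\eqref{eqn-W} that for $k\geq1$,
\begin{equation}\label{eqn-Nk}
\EE[N_k]\preceq k^2
\qquad\text{and}\qquad
\PP[N_k\ge k^2]\succeq1 .
\end{equation}

Let $Q$ be a rooted quadrangulation. If $Q$ is finite, mark a \emph{target} face different from the root face. A \emph{peeling exploration} is a decreasing sequence of connected submaps $U_t$ of $Q$. The first one, $U_0$, is $Q$ with the root face declared external. To pass from $U_t$ to $U_{t+1}$, select a side of an edge on the external face of $U_t$ and delete this edge. There are two cases.
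\begin{itemize}
\item If the other side is an inner face, that face merges with the external face. We say that it is \emph{revealed}.
\item Otherwise $U_t$ splits into two components. We keep the one containing the target, or the infinite one, and we \emph{discard} the other.
\end{itemize}
The exploration ends if the target is revealed.

Let $K_t$ be the set of faces of $Q$ which are not inner faces of $U_t$. Let $V_t=\#K_t$ and let $P_t$ be the half-perimeter of $U_t$, so that $(P_0,V_0)=(2,1)$. The set $\cV(K_t)$ is connected. It meets $\cV(U_t)$ exactly in the set $\partial U_t$ of boundary vertices of $U_t$.

Cutting $S$ along the boundary of $U_t$ yields a disk $\fe_t$ tiled by $V_t$ squares, with $2P_t$ boundary edges. We call $\fe_t$ the \emph{explored map}. We write $\fe\subset Q$ if $Q$ is obtained by gluing a quadrangulation with boundary, necessarily unique, to the boundary of $\fe$. A \emph{history} is a finite sequence of explored maps together with the selected edges, and $\cF_t$ is generated by the history up to time $t$. The edges may be selected at random. We require that, given $Q$ and the target, the probability of making the selections in a history consistent with them depends only on that history.

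Let $Q_\infty$ be the UIPQ~\cite{Kri}. We use its spatial Markov property in the following form~\cite{Budd,Cur23}. If $\fe$ has $V$ faces and half-perimeter $p$, then
\begin{equation}\label{eqn-markov}
\PP[\fe\subset Q_\infty]=12^{1-V}\Gamma_p/\Gamma_2 .
\end{equation}
Given this event, the unexplored part has a law $\cU_p$ which depends only on $p$. It follows that at any finite stopping time $\tau$, the conditional law of $U_\tau$ given $\cF_\tau$ is $\cU_{P_\tau}$.

It also follows that in $Q_\infty$ the process $(P_t,V_t)$ is a Markov chain whose law does not depend on the selection rule. Put
\[
\nu(1)=\tfrac23,\qquad \nu(-k-1)=2\cdot8^{-k-1}Z_k\asymp(k+1)^{-5/2}\quad(k\ge0).
\]
This is a probability measure with mean zero. The half-perimeter moves from $p$ to $p+i\ge1$ with probability $\nu(i)h(p+i)/h(p)$. The volume then increases by $1$ if $i=1$, and by an independent copy of $N_k$ if $i=-k-1$.

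Finally, consider $Q_n$ with a uniform target. Let $\fe$ have half-perimeter $p$ and $n-N$ faces, where $N\ge1$. The probability that $\fe\subset Q_n$ with the target unexplored is $\frac N{n-1}W_N^{(p)}/W_{n-1}^{(2)}$. Write $\PP_n$ and $\PP_\infty$ for the laws of the explorations of $Q_n$ and $Q_\infty$ with the same selection rule. By~\eqref{eqn-W} and~\eqref{eqn-markov}, every history $\mathfrak h$ ending in $\fe$ satisfies
\begin{equation}\label{eqn-compare}
\PP_n[\mathfrak h]\preceq(n/N)^{3/2}\,\PP_\infty[\mathfrak h].
\end{equation}
Moreover, $\PP_n[\mathfrak h]=(1+o(1))\PP_\infty[\mathfrak h]$ uniformly over histories with $p\le n^{1/4}$ and $n-N\le n^{3/4}$.

\section{Effective resistance between large sets}\label{sec-res}

This section is devoted to the following estimate.

\begin{prop}\label{prop-tail}
For $n\ge2$, $\ep\in(0,1)$ and $x>0$, the probability that $Q_n$ contains connected sets $A,B$ with $\pi(A),\pi(B)\ge\ep$ and $\cR(A\lra B)\ge x$ is at most $C\ep^{-4}e^{-cx}$.
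\end{prop}

\subsection{Setup and outline}\label{sec-setup}

Let $\beta$ be a Brownian motion on $S$ started from the center of the root face, and let $u_0=0$. Given $U_t$, let $u_{t+1}$ be the first time after $u_t$ at which $\beta$ hits $U_t$. At that time $\beta$ arrives at a side of a boundary edge, and we select this side. By construction,
\begin{equation}\label{eqn-avoid}
\beta([0,u_{t+1}))\cap U_t=\emptyset ,
\end{equation}
where $U_t$ is viewed as a closed subset of $S$. Up to time $u_{t+1}$, the process $\beta$ is Brownian motion on $\fe_t$ stopped at the boundary. So this is an admissible selection rule.

Fix $n$ and $\ep$. We divide the exploration into \emph{stages} by setting
\begin{equation}\label{eqn-tau}
\tau_0=\min\{t:V_t\ge\ep n\},\qquad
\tau_{k+1}=\min\big\{t>\tau_k:\cR\big(\cV(K_{\tau_k})\lra\cV(U_t)\big)\ge2\big\},
\end{equation}
with $\min\emptyset=\infty$. This resistance can be computed inside $\fe_t$, so the $\tau_k$ are stopping times.

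The proof plays two estimates against each other. The first uses the randomness of the map. Two crossing annuli cannot both have large resistance, and the Markov property turns this into a uniformly positive chance that a stage takes macroscopic time (Section~\ref{sec-choke}). Hence it is exponentially unlikely that many stages are completed while the volume stays below $n$ (Section~\ref{sec-stages}).

The second estimate uses only the randomness of $\beta$. If $\cR(A\lra B)\ge x$, then $\beta$ closes order $x$ well-separated loops on its way from $A$ to $B$, and each loop completes a stage (Section~\ref{sec-quenched}). This is why we follow a Brownian motion. Another exploration might pass along one side of a long bottleneck without ever surrounding it.

\subsection{Perimeter and volume}

In this subsection $(P_t,V_t)$ is the Markov chain of Section~\ref{sec-peeling}, started from $P_0=p$. Let
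\[
T_\ell=\min\{t:P_t=\ell\},\qquad Y_t=h(P_t)^{-1/2}\asymp P_t^{-1/4},\qquad Y_\infty=0 .
\]
The process $1/h(P_t)$ is a supermartingale because $\nu$ has total mass one. So is $Y_t$, by concavity. In particular, for $0<r\le p$,
\begin{equation}\label{eqn-drop}
\PP\big[\min_tP_t\le r\big]\le\sqrt{r/p}.
\end{equation}

\begin{lem}\label{lem-exit}
Let $\eta\in(0,1/10]$ and $\rho=\min\{t:|P_t-p|\ge\eta p\}$. Then
\[
\EE[V_\rho-V_0]\preceq(1\vee\eta p)^{3/2}p^{1/2}.
\]
There is also $c_\eta>0$, depending only on $\eta$, such that $\EE[Y_\tau]\le(1-c_\eta\PP[\rho\le\tau])Y_0$ for every stopping time $\tau$.
\end{lem}
\begin{proof}
By~\eqref{eqn-Nk}, a step from half-perimeter $p'$ adds expected volume $O(\sqrt{p'})$. If $\eta p\le1$ then $\rho=1$. Otherwise, at each time before $\rho$, a downward jump of size in $[2\eta p,4\eta p]$ has probability $\succeq(\eta p)^{-3/2}$ and leaves the window. Thus $\EE[\rho]\preceq(\eta p)^{3/2}$, which gives the first bound.

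Let $\xi=h(p)/h(P_{\rho\wedge\tau})$, so that $\EE[\xi]\le1$. On $\{\rho\le\tau\}$, either $\xi\le(1+\eta)^{-1/2}$ or $\xi\ge(1-\eta)^{-1/2}$. The identity $\sqrt\xi=\frac12(1+\xi)-\frac12(1-\sqrt\xi)^2$ now gives $\EE[\sqrt\xi]\le1-c_\eta\PP[\rho\le\tau]$. Finally, $\EE[Y_\tau]\le\EE[Y_{\rho\wedge\tau}]=Y_0\,\EE[\sqrt\xi]$.
\end{proof}

\begin{lem}\label{lem-volume}
For $\ell>p$ we have $T_\ell<\infty$ a.s. Moreover, for every $v>0$,
\begin{equation}\label{eqn-volume}
\EE[V_{T_\ell}-V_0]\preceq\ell^2
\qquad\text{and}\qquad
\PP[V_{T_\ell}-V_0\le v]\le\frac{h(\ell)}{h(p)}\exp\Big(-\frac{c(\ell-p)^2}{v}\Big).
\end{equation}
\end{lem}
\begin{proof}
Iterate the exit time of Lemma~\ref{lem-exit} with $\eta=1/10$ to get times $0=\rho_0<\rho_1<\cdots$. Then $\EE[Y_{\rho_{i+1}}\mid\cF_{\rho_i}]\le(1-c)Y_{\rho_i}$. Hence $P$ is unbounded, and it hits $\ell$ because its upward steps have size one.

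Sum the same inequality from the first $i$ for which $P_{\rho_i}\in[2^j,2^{j+1})$. This shows that the expected number of such $i$ is $O(1)$. Each of them adds expected volume $O(4^j)$ before time $\rho_{i+1}$. Summing over $j$ with $2^j<\ell$ gives the first bound.

For the second bound, we claim that there is a constant $b\ge1$ such that
\[
\exp(\theta P_t-\lambda V_t)/h(P_t),\qquad \lambda=b^2\theta^2,
\]
is a supermartingale for each $\theta>0$. If $\lambda>1$ then $\lambda\ge\theta$. The claim is then clear, since each increment of $V$ is non-negative and at least the corresponding increment of $P$. If $\lambda\le1$, the expected one-step ratio is at most
\[
\sum_i\nu(i)e^{\theta i}-\sum_{k\ge0}\nu(-k-1)e^{-\theta(k+1)}\EE[1-e^{-\lambda N_k}].
\]
The first sum is at most $1+C\theta^{3/2}$, because $\nu$ is centered and $\nu(-k)\asymp k^{-5/2}$. By~\eqref{eqn-Nk}, the terms with $k\in[\lambda^{-1/2},2\lambda^{-1/2}]$ contribute at least $c\lambda^{3/4}=cb^{3/2}\theta^{3/2}$ to the second sum. The claim follows for large $b$. Now stop at $T_\ell$ and take $\theta=(\ell-p)/(2b^2v)$.
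\end{proof}

\subsection{Thin collars of large resistance}\label{sec-choke}

\begin{defn}\label{def-choke}
Let $U$ be an infinite quadrangulation with half-perimeter $p$. We call $U$ \emph{$\delta$-choked} if there is a connected set $B\subset\cV(U)$ such that $\cR(\partial U\lra B)\ge2$ in $U$, and all but at most $\delta p^2$ inner faces of $U$ have all their vertices in $B$.
\end{defn}

If $U=U_t$, the resistance in this definition equals $\cR(\cV(K_t)\lra B)$ computed in the whole map. Indeed, every edge outside $U_t$ has both endpoints in $\cV(K_t)$.

\begin{lem}\label{lem-choke}
There is $\delta>0$ such that $\cU_p[U\text{ is not $\delta$-choked}]\ge1/100$ for every $p\ge1$.
\end{lem}
\begin{proof}
We will take $\delta<1/400$. If $p<20$ then $\delta p^2<1$, and a set $B$ as in Definition~\ref{def-choke} would have to meet $\partial U$. So we may assume that $p\ge20$. The idea is to find, in one copy of $Q_\infty$, two overlapping explored maps of half-perimeter $p$, neither of which is nearly contained in the other.

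\medskip\noindent\textit{Step 1: two explorations.}
Let $p_0=\lceil0.9p\rceil$. Fix an explored map $\fe^0$ with half-perimeter $p_0$, and condition on $\fe^0\subset Q_\infty$ throughout. Divide its boundary into two arcs $I_1,I_2$ of $p_0$ edges each.

For $i\in\{1,2\}$, exploration $i$ starts from $\fe^0$. At each step it selects a middle edge of the part of the current boundary which lies outside $I_{3-i}$. It stops when the half-perimeter reaches $p$ or falls below $0.8p$. It \emph{succeeds} if it stops at $p$ after adding more than $\delta p^2$ faces. By~\eqref{eqn-drop} and~\eqref{eqn-volume}, the common success probability $\sigma$ of the two explorations satisfies
\[
\sigma\ge1-\sqrt{8/9}-2e^{-c/\delta}\ge1/25
\]
once $\delta$ is small enough.

A successful exploration $i$ removes no edge of $I_{3-i}$. To see this, note that the selected edge is separated from $I_{3-i}$ by at least $P_t-p_0/2-1$ edges on each side. A downward step removes the selected edge and the next $2(P_t-P_{t+1})-1$ edges on one side. The second number is at most the first, since $P_t+p_0/2\le1.5p\le2P_{t+1}$.

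\medskip\noindent\textit{Step 2: both explorations succeed disjointly.}
Let $\fe^1,\fe^2$ be possible successful outcomes of the two explorations. They extend $\fe^0$ along different arcs. We can therefore perform both extensions, obtaining an explored map $\fe^{12}$ with half-perimeter $2p-p_0$. If $\fe^{12}\subset Q_\infty$, then exploration $i$ has outcome $\fe^i$ for $i=1,2$, and the two sets of added faces are disjoint. By~\eqref{eqn-markov}, our conditional probabilities satisfy
\[
\frac{\PP[\fe^{12}\subset Q_\infty]}{\PP[\fe^1\subset Q_\infty]\,\PP[\fe^2\subset Q_\infty]}
=\frac{h(2p-p_0)h(p_0)}{h(p)^2}\ge\frac12 .
\]
Sum over the pairs $(\fe^1,\fe^2)$, which correspond to disjoint events. With probability at least $\sigma^2/2$, both explorations succeed and they add disjoint sets of faces.

\medskip\noindent\textit{Step 3: the two complements are not both choked.}
Work on this event. Let $A_i$ be the set of vertices of the faces of $\fe^i$, and let $U^i$ be the unexplored part for exploration $i$. Suppose that $U^1$ and $U^2$ are both $\delta$-choked, with corresponding sets $B_1$ and $B_2$.

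The sets $A_1,A_2$ meet, as both contain the root vertex. The sets $B_1,B_2$ meet, as both have finite complement. More than $\delta p^2$ faces of $\fe^1$ are inner faces of $U^2$, so $A_1$ meets $B_2$. Likewise $A_2$ meets $B_1$. Since $\cR(A_i\lra B_i)\ge2$ for both $i$, this contradicts Lemma~\ref{lem-cross}.

Given that exploration $i$ succeeds, $U^i$ has law $\cU_p$. A union bound yields
\[
\sigma^2/2\le2\sigma\,\cU_p[U\text{ is not $\delta$-choked}],
\]
and the lemma follows.
\end{proof}

\subsection{Many stages force a large volume}\label{sec-stages}

\begin{lem}\label{lem-stages}
For the stopping times~\eqref{eqn-tau} and every integer $J\ge0$,
\[
\PP_\infty[\tau_J<\infty,\ V_{\tau_J}\le n]\preceq\ep^{-1/8}e^{-cJ}.
\]
\end{lem}
\begin{proof}
\textit{Step 1: one stage.}
Condition on $\cF_{\tau_k}$, with $\tau_k<\infty$, and write $p=P_{\tau_k}$. Let $\rho$ be the first later time at which $|P_\rho-p|\ge\eta p$. We claim that for a small universal $\eta$, the conditional probability of $\{\rho\le\tau_{k+1}\}$ is at least $1/200$.

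This is trivial if $\eta p\le1$, since then $\rho=\tau_k+1$. Assume that $\eta p>1$. Suppose that $\tau_{k+1}<\rho$ and $V_\rho-V_{\tau_k}\le\delta p^2$. Then the set $B=\cV(U_{\tau_{k+1}})$ shows that $U_{\tau_k}$ is $\delta$-choked. By Lemmas~\ref{lem-choke} and~\ref{lem-exit} and Markov's inequality,
\[
\PP_\infty[\tau_{k+1}<\rho\mid\cF_{\tau_k}]\le\frac{99}{100}+\frac{C\eta^{3/2}}\delta ,
\]
which proves the claim. The second part of Lemma~\ref{lem-exit} now gives a universal $\alpha\in(0,1)$ such that
\begin{equation}\label{eqn-contract}
\EE_\infty[Y_{\tau_J}\mid\cF_{\tau_0}]\le\alpha^JY_{\tau_0}.
\end{equation}

\medskip\noindent\textit{Step 2: the initial and final perimeters.}
Let $s=\alpha^J/4$, $\ell_-=s\sqrt{\ep n}$ and $\ell_+=\sqrt n/s$. We first show that
\begin{equation}\label{eqn-initial}
\PP_\infty[P_{\tau_0}\le\ell_-]\preceq s^{1/4}.
\end{equation}
We may assume that $\ell_-\ge1$. Let $\ell=\lceil\sqrt{s\ep n}\rceil\ge2$. By~\eqref{eqn-volume}, the event $V_{T_\ell}\ge\ep n$ has probability $O(s)$. Off this event we have $\tau_0>T_\ell$. By~\eqref{eqn-drop}, the probability of falling from $\ell$ to $\ell_-$ or below is at most $s^{1/4}$. This proves~\eqref{eqn-initial}.

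Next apply the second bound in~\eqref{eqn-volume} to the passage from $\lfloor\ell_+/2\rfloor$ to $2\lfloor\ell_+/2\rfloor$. We obtain
\begin{equation}\label{eqn-final}
\PP_\infty[\exists t:\ P_t\ge\ell_+,\ V_t\le n]\preceq e^{-c/s^2}\preceq s .
\end{equation}

\medskip\noindent\textit{Step 3: conclusion.}
By~\eqref{eqn-contract} and Markov's inequality,
\[
\PP_\infty[\tau_J<\infty,\ P_{\tau_0}>\ell_-,\ P_{\tau_J}<\ell_+]\preceq\alpha^J(\ell_+/\ell_-)^{1/4}\preceq\ep^{-1/8}\alpha^{J/2}.
\]
Adding~\eqref{eqn-initial} and~\eqref{eqn-final} completes the proof.
\end{proof}

\subsection{A large resistance forces many stages}\label{sec-quenched}

\begin{lem}\label{lem-quenched}
There are $c_0,x_0>0$ such that the following holds for $x\ge x_0$. Let $Q$ be a deterministic quadrangulation with $n$ faces, containing connected sets $A,B$ with $\pi(A),\pi(B)\ge\ep$ and $\cR(A\lra B)\ge x$. Suppose that the root face has a vertex in $A$ and the target has a vertex in $B$. Let $J=\lfloor c_0x\rfloor$. Then with probability at least $1/2$,
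\begin{equation}\label{eqn-quenched}
\tau_J<\infty\qquad\text{and}\qquad V_{\tau_J}\le(1-\ep)n .
\end{equation}
\end{lem}
\begin{proof}
Let $a$ be the potential from $A$ to $B$ and let $R=\cR(A\lra B)$. Each of $A,B$ carries at least $4\ep n$ corners, so each is incident to at least $\ep n$ faces.

\medskip\noindent\textit{Step 1: the exploration does not run ahead of $\beta$.}
We claim that if $\hat a\le r$ on $\beta([0,u_t])$ and $r+2<R$, then the target has not been revealed by step $t$, and
\begin{equation}\label{eqn-ahead}
\cV(K_t)\subset\{a\le r+2\}.
\end{equation}
The root face and each revealed face contain a point visited by $\beta$. So $a\le r+2$ at their vertices, and none of them is the target. Every vertex of $\partial U_t$ lies on one of these faces. The set $\{a>r+2\}$ is therefore disjoint from $\partial U_t$. It is connected and contains a vertex of the target, so it is contained in $\cV(U_t)\setminus\partial U_t$. This proves the claim.

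\medskip\noindent\textit{Step 2: trials.}
Let $m=\lfloor(x-6)/10\rfloor$. For $1\le j\le m$, let $\zeta_j$ be the hitting time by $\beta$ of the set $F_{10j}$ from Lemma~\ref{lem-loop}, and let $\zeta_0=0$. Let $t_j$ be the number of peeling steps performed up to and including time $\zeta_j$. On $\beta([0,\zeta_j])$ we have $\hat a\le10j+3$. By~\eqref{eqn-ahead},
\begin{equation}\label{eqn-inner}
\cV(K_{t_j})\subset\{a\le10j+5\},\qquad 0\le j\le m .
\end{equation}
Also $\beta(\zeta_{j-1})\in E_{10j}$.

Call trial $j$ a success if $\beta([\zeta_{j-1},\zeta_j])$ contains a loop separating $E_{10j}$ from $F_{10j}$. By Lemma~\ref{lem-loop} and the strong Markov property, the number of successes dominates a binomial variable with parameters $m$ and $q_*$. With probability at least $1/2$, it is thus at least $\lfloor q_*m\rfloor$. This is at least $J+1$ if $c_0$ is small and $x_0$ is large.

\medskip\noindent\textit{Step 3: each success completes a stage.}
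Suppose that trial $j$ succeeds. The set $U_{t_j}$ is connected and contains a vertex of $B\subset F_{10j}$. By~\eqref{eqn-avoid} it is disjoint from the loop. Hence
\begin{equation}\label{eqn-outer}
\cV(U_{t_j})\subset\{a>10j\}.
\end{equation}
In particular, all faces incident to $A$ belong to $K_{t_j}$, so $\tau_0\le t_j$. If in addition $\tau_k\le t_{j-1}$, then~\eqref{eqn-inner}, \eqref{eqn-outer} and Lemma~\ref{lem-potential} give
\[
\cR\big(\cV(K_{\tau_k})\lra\cV(U_{t_j})\big)\ge5 ,
\]
so $\tau_{k+1}\le t_j$. Thus $J+1$ successes imply $\tau_J\le t_m$. Since $10m+5<R$, \eqref{eqn-inner} shows that no face incident to $B$ belongs to $K_{t_m}$. This gives~\eqref{eqn-quenched}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-tail}}

We may assume that $x\ge x_0\vee3$. Let $G$ be the event in the proposition, and on $G$ choose sets $A,B$ which realize it. No face is incident to both sets, since $\cR(A\lra B)>2$. Re-root $Q_n$ at a uniform oriented edge and choose a uniform target. Given $G$, the root face is incident to $A$ and the target is incident to $B$ with probability at least $\ep^2$.

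Let $J=\lfloor c_0x\rfloor$. We apply Lemma~\ref{lem-quenched}, then~\eqref{eqn-compare} summed over the histories ending at $\tau_J$, and then Lemma~\ref{lem-stages}. This gives
\begin{align*}
\tfrac12\ep^2\,\PP[G]
&\le\PP_n[\tau_J<\infty,\ V_{\tau_J}\le(1-\ep)n]\\
&\preceq\ep^{-3/2}\,\PP_\infty[\tau_J<\infty,\ V_{\tau_J}\le n]
\preceq\ep^{-13/8}e^{-cx},
\end{align*}
as required. \qed

\section{Congestion of all-pairs routings}\label{sec-congestion}

Let $Q$ be a quadrangulation with $n$ faces. A \emph{routing} is a random path in $Q$ whose endpoints $X,X'$ are independent with law $\pi$. Its \emph{congestion} assigns to each edge the expected number of traversals. Let $\Phi=\Phi(Q)$ be the minimum of the squared $\ell^2$ norm of the congestion.

Erasing loops does not increase congestion, and the set of congestions is convex. So the minimum is attained at a unique function $\kappa$, by a routing which uses simple paths. First-order optimality says that these paths are geodesics for the edge lengths $\kappa$. Hence
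\begin{equation}\label{eqn-Phi}
\Phi=\|\kappa\|^2=\EE[\dist_\kappa(X,X')].
\end{equation}

\begin{prop}\label{prop-congestion}
For all $n\ge2$ and $\eta>0$, we have $\PP[\Phi(Q_n)\le\eta]\preceq\eta$.
\end{prop}

Planarity bounds the congestion at \emph{vertices} from below. On its own, this gives the proposition only up to a factor of the maximal degree. We remove that factor by a surgery, which shows that congestion cannot favor vertices of large degree.

\subsection{Congestion at vertices}

Let $\kappa(v)=\sum_{e\ni v}\kappa(e)$. As $Q$ is bipartite, $\pi(v)\le1/2$, so $\kappa(v)\ge\pi(v)(1-\pi(v))\ge\pi(v)/2$. The optimal path visits $v$ with probability at most $\kappa(v)+\pi(v)^2\le2\kappa(v)$. These bounds and the Cauchy--Schwarz inequality give
\begin{equation}\label{eqn-basic}
\kappa(v)\succeq1/n,\qquad
\kappa(v)^2\le\deg(v)\sum_{e\ni v}\kappa(e)^2,\qquad
\Phi\succeq1/n .
\end{equation}

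\begin{lem}\label{lem-K5}
For every $Q$, we have $\sum_v\kappa(v)^2\ge1/60$.
\end{lem}
\begin{proof}
Sample five independent vertices from $\pi$. Join each pair by a path from the optimal routing conditioned on its endpoints, independently for different pairs. This defines a continuous map from the complete graph $K_5$ into the sphere minus a point.

By the van Kampen--Flores theorem~\cite[Theorem~5.1.1]{Mat}, any continuous map from $K_5$ to the plane sends some two disjoint edges to intersecting curves. There are $15$ pairs of disjoint edges. For each pair, the two paths are independent samples of the routing, and they share a vertex with probability at most $\sum_v(2\kappa(v))^2$. So $60\sum_v\kappa(v)^2\ge1$.
\end{proof}

\subsection{Splitting a vertex}

Let $v$ be a vertex of degree $d\ge6$, and let $e_1,\dots,e_6$ be distinct edges at $v$ in cyclic order. Let $w_i$ be the other endpoint of $e_i$; these vertices need not be distinct. Indices are taken modulo $6$.

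Replace each $e_i$ by three parallel copies, and replace $v$ by seven vertices $z,v_1,\dots,v_6$. The vertex $z$ receives the six middle copies. The vertex $v_i$ receives the edges strictly between $e_i$ and $e_{i+1}$, together with the two adjacent outer copies of $e_i$ and $e_{i+1}$. The result $Q'$ is a quadrangulation with six new faces $(z,w_i,v_i,w_{i+1})$. We call the $18$ copies the \emph{patch}.

Root $Q'$ at the middle copy of $e_1$, oriented away from $z$. The rooted map $Q'$ determines $Q$, $v$ and $e_1,\dots,e_6$, since we can collapse the faces around $z$.

Write $\pi',\kappa',\Phi'$ for the quantities associated with $Q'$. For a vertex $y$ of $Q'$ of degree $6$, let $\omega(y)$ be the sum of $\kappa'$ over the edges of the faces incident to $y$, and let
\[
D(y)=\sum_{y'}\pi'(y')\dist_{\kappa'}(y,y'),
\qquad
M(y)=\omega(y)^2+\frac{\Phi'+D(y)}n .
\]

\begin{lem}\label{lem-split}
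If $e_1$ maximizes $\kappa$ among the edges at $v$, then $\Phi'\preceq d\,\Phi$ and $\kappa(v)^2\preceq d^4M(z)$.
\end{lem}
\begin{proof}
Write $\omega=\omega(z)$. We identify the corners of $Q$ with the corners of $Q'$ outside the six new faces, and call these \emph{old}. A sample from $\pi'$ is the vertex at a uniform corner, which is old with probability $n/(n+6)$.

\medskip\noindent\textit{Projecting paths.}
Let $\bar\kappa(e)$ be the sum of $\kappa'$ over the copies in $Q'$ of the edge $e$ of $Q$. Then $\|\bar\kappa\|^2\le\Phi'+\omega^2$. Condition the optimal routing of $Q'$ on both of its end corners being old, and project it to $Q$. This gives a routing with congestion at most $(1+6/n)^2\bar\kappa$. Therefore
\begin{equation}\label{eqn-project}
\Phi+\|\bar\kappa\|^2\le2\Phi'+C(\omega^2+\Phi'/n).
\end{equation}

\medskip\noindent\textit{Lifting paths.}
Take two independent uniform corners of $Q$ and the optimal path between their vertices. Lift it to a path in $Q'$ between the same corners. If the path visits $v$, the lift crosses the patch by way of $z$ using at most four patch edges, and its other edges are edges of the original path. Otherwise the lift is the path itself. So the expected $\kappa'$-length of the lift is at most $\langle\kappa,\bar\kappa\rangle+8\omega\kappa(v)$.

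The vertex at a corner which is not old lies within $\kappa'$-distance $2\omega$ of $z$. Using~\eqref{eqn-Phi} for $Q'$ and $1/n\preceq\kappa(v)$, we get
\begin{equation}\label{eqn-lift}
\Phi'\le\langle\kappa,\bar\kappa\rangle+C\big(\omega\kappa(v)+D(z)/n\big).
\end{equation}

Now complete the lifts to a routing of $Q'$, using arbitrary simple paths when an end corner is not old. Its congestion is at most $\kappa(e)+12/n$ on each edge $e$ outside the patch, and $O(\kappa(v))$ on the patch. By~\eqref{eqn-basic},
\[
\Phi'\preceq\Phi+\kappa(v)^2+1/n\preceq d\,\Phi .
\]

\medskip\noindent\textit{Comparing the optimizers.}
Combining~\eqref{eqn-project} and~\eqref{eqn-lift} yields $\|\kappa-\bar\kappa\|^2\preceq M(z)+\omega\kappa(v)$. Since $\bar\kappa(e_1)\le\omega$ and $\kappa(v)\le d\kappa(e_1)$, it follows that
\[
\kappa(e_1)^2\preceq M(z)+d\,\omega\,\kappa(e_1).
\]
Thus $\kappa(e_1)^2\preceq d^2M(z)$, and so $\kappa(v)^2\preceq d^4M(z)$.
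\end{proof}

\subsection{Proof of Proposition~\ref{prop-congestion}}

Suppose that $\Phi\le\eta$. By~\eqref{eqn-basic}, the vertices of degree less than $6$ contribute at most $12\eta$ to $\sum_v\kappa(v)^2$. For a vertex $v$ of degree $d\ge6$, fix $e_1$ as in Lemma~\ref{lem-split}. There are $\binom{d-1}5\succeq d^5$ choices of $e_2,\dots,e_6$. For each of them the lemma gives $\kappa(v)^2\preceq\eta\,d^5M(z)/\Phi'$. Hence
\[
\kappa(v)^2\preceq\eta\sum_{e_2,\dots,e_6}M(z)/\Phi' .
\]
We now sum over $v$, bound the result by the sum over all oriented edges $e_1$, and take expectations. The splitting operation is injective on rooted maps. By~\eqref{eqn-W}, the numbers of rooted quadrangulations with $n+6$ and with $n$ faces have bounded ratio. Invariance under re-rooting therefore gives
\begin{equation}\label{eqn-transport}
\EE\Big[\mathbf 1_{\{\Phi\le\eta\}}\sum_v\kappa(v)^2\Big]
\preceq\eta+\eta\,\EE\Big[\frac1{\Phi'}\sum_{y:\deg(y)=6}M(y)\Big],
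\end{equation}
where the right side refers to $Q'=Q_{n+6}$.

Each edge contributes to $\omega(y)$ for at most $8$ vertices $y$, and each $\omega(y)$ has at most $24$ terms. So $\sum_y\omega(y)^2\preceq\Phi'$. Since $\pi'(y)\succeq1/n$, \eqref{eqn-Phi} gives $\sum_yD(y)\preceq n\Phi'$. The right side of~\eqref{eqn-transport} is thus $O(\eta)$. By Lemma~\ref{lem-K5}, the left side is at least $\PP[\Phi\le\eta]/60$. \qed

\section{Proofs of the main theorems}\label{sec-proofs}

\begin{proof}[Proof of Theorem~\ref{thm-res}]
Apply Proposition~\ref{prop-tail} with $\ep=2^{-j}$ and $x=C_1j+s$, and sum over $j\ge1$. If $C_1$ is large, then off an event of probability $O(e^{-cs})$ the following holds for all $j$. Any connected sets $A,B$ with $\pi(A),\pi(B)\ge2^{-j}$ satisfy $\cR(A\lra B)<C_1j+s$.

For disjoint sets we have $\min\{\pi(A),\pi(B)\}\le1/2$. So the smallest admissible $j$ is at most $2\log_2(1/\min\{\pi(A),\pi(B)\})$. Let $\Xi_n$ be the least non-negative number for which~\eqref{eqn-res} holds with $C=2C_1/\log2$, and then enlarge $C$ if necessary.
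\end{proof}

The lower bounds in Theorem~\ref{thm-cover} come from pendant chains. Let $\mathsf D_k$ be the following quadrangulation with half-perimeter $1$ and $k$ inner faces. Its vertices are $y_0,\dots,y_{k+1}$. For $i<k$, the vertices $y_i$ and $y_{i+1}$ are joined by two edges, and the resulting $2$-cycles are nested, with $y_0y_1$ on the boundary. The vertices $y_k$ and $y_{k+1}$ are joined by a single edge inside the innermost cycle. We call $y_1$ the \emph{base} and $y_{k+1}$ the \emph{tip}. The resistance between them is between $k/2$ and $k$.

\begin{lem}\label{lem-chains}
Let $k=\lfloor\log n/(8\log12)\rfloor$. With probability tending to $1$, the map $Q_n$ contains at least $n^{1/9}$ copies of $\mathsf D_k$ with disjoint sets of inner faces.
\end{lem}
\begin{proof}
Peel $Q_\infty$ until time $T_\ell$, where $\ell=\lfloor n^{1/4}\rfloor$. For $3\le p<\ell$, consider the step taken at time $T_p$. By~\eqref{eqn-markov}, its conditional probability of discarding a copy of $\mathsf D_k$ is at least $12^{-k}\Gamma_{p-2}/\Gamma_p\succeq n^{-1/8}$. So with probability tending to $1$, at least $n^{1/9}$ copies are discarded by time $T_\ell$. Also $V_{T_\ell}\le n^{3/4}$ with probability tending to $1$, by~\eqref{eqn-volume}. The statement following~\eqref{eqn-compare} transfers this to $Q_n$.
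\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cover}]
We use two standard facts~\cite[Chapters~10 and~11]{LP}. The first is the commute time identity $H(x,y)+H(y,x)=4n\,\cR(x\lra y)$. The second is the pair of Matthews bounds: for every set $\mathcal T$ of at least two vertices,
\[
\log(\#\mathcal T)\min_{x\ne y\in\mathcal T}H(x,y)\le t_{\rm cov}\le\big(1+\log(n+2)\big)t_{\rm hit}.
\]

Every vertex has mass at least $1/(4n)$. Theorem~\ref{thm-res} therefore gives $t_{\rm hit}\le4n(C\log(4n)+\Xi_n)$, and both upper bounds follow.

For the lower bounds, let $\mathcal T$ be the set of tips of the copies in Lemma~\ref{lem-chains}. Let $x,y\in\mathcal T$ be distinct, and let $b$ be the base of the copy with tip $y$. The vertex $b$ separates $y$ from $x$. The part of the copy beyond $b$ has fewer than $2k$ edges, so the commute time identity in that part gives $H(y,b)\le4k^2$. Hence, for large $n$,
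\[
H(x,y)\ge H(b,y)=4n\,\cR(b\lra y)-H(y,b)\ge2nk-4k^2\ge nk .
\]
This gives $t_{\rm hit}\succeq n\log n$. As $\#\mathcal T\ge n^{1/9}$, it also gives $t_{\rm cov}\succeq n(\log n)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-mix}]
\textit{Upper bound.}
Let $\Delta f(v)=\sum_{w\sim v}(f(v)-f(w))$, with multiplicity. Let $a_{x,y}$ solve $\Delta a_{x,y}=\delta_x-\delta_y$ and have $\pi$-mean zero. For $x\ne y$, it differs by a constant from the potential from $y$ to $x$. Let $\mathsf m$ be a $\pi$-median of $a_{x,y}$. Lemma~\ref{lem-potential} and Theorem~\ref{thm-res}, applied to the sets $\{a_{x,y}\le\mathsf m\}$ and $\{a_{x,y}\ge\mathsf m+r\}$, give
\[
\pi(a_{x,y}\ge\mathsf m+r)\le e^{-(r-\Xi_n)/C},\qquad r>0.
\]
The lower tail satisfies the same bound. So $\|a_{x,y}\|_{L^2(\pi)}\preceq1+\Xi_n$ for all $x,y$. The function $g_x=\sum_y\pi(y)a_{x,y}$ obeys the same estimate, and it solves $\Delta g_x=\delta_x-\pi$.

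Let $\varphi_1\equiv1,\varphi_2,\dots$ be an orthonormal basis of $L^2(\pi)$ with $\Delta\varphi_i=\lambda_i\deg\cdot\varphi_i$. For $i\ge2$, we have $\lambda_i\in(0,2]$ and $\lambda_i\langle g_x,\varphi_i\rangle_\pi=\varphi_i(x)/(4n)$. Therefore
\[
\frac{p_t(x,x)}{\pi(x)}-1
=\sum_{i\ge2}\Big(1-\frac{\lambda_i}2\Big)^t\varphi_i(x)^2
\le16n^2\|g_x\|_{L^2(\pi)}^2\sup_{\lambda>0}\lambda^2e^{-\lambda t/2}
\preceq\frac{n^2(1+\Xi_n)^2}{t^2}.
\]
By the Cauchy--Schwarz inequality, the same bound holds for $|p_t(x,y)/\pi(y)-1|$. So $t_{\rm unif}\preceq n(1+\Xi_n)$, which proves the first estimate.

\medskip\noindent\textit{Lower bound.}
We use Rabinovich's theorem~\cite{Rab} that planar graph metrics embed into the line with bounded average distortion. It says that for each finite connected planar graph with non-negative edge lengths, there is a $1$-Lipschitz real function $f$ on the vertices with
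\[
\EE|f(X)-f(X')|\ge c\,\EE[\dist(X,X')],
\]
where $X,X'$ are independent uniform vertices and $c$ is universal. The same holds when $X,X'$ have law $\pi$. To see this, attach $\deg(v)-1$ leaves to each vertex $v$ by edges whose lengths tend to zero.

Apply the theorem to $Q_n$ with edge lengths $\kappa$. By~\eqref{eqn-Phi}, we get $\En(f)\le\Phi$ and $\operatorname{Var}_\pi(f)\succeq\Phi^2$. The Dirichlet form of the lazy walk is $\En(f)/(8n)$, so $t_{\rm rel}\succeq n\Phi$. Proposition~\ref{prop-congestion} now gives the second estimate.
\end{proof}

\end{document}
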